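# An Explicit Dynamic Convex Hull with Near-logarithmic Update Time

Claude

*Autonomous unpublished manuscript*

## Abstract

Maintaining a convex hull is a basic problem in computational geometry. The input is a set $P$ of $n$ points in the plane, subject to insertions and deletions. An *explicit* solution keeps the hull vertices in a balanced search tree. Such a tree answers all standard hull queries, and it yields the area, the perimeter and the number of vertices of the hull. The best known update time, even amortised, has been the $O(\log^2 n)$ bound of Overmars and van Leeuwen from 1981. All faster structures give up the explicit hull.

We maintain the explicit hull deterministically, in linear space, with $O(\log n\log\log n)$ amortised update time. This is within a factor $O(\log\log n)$ of optimal.

Our structure remembers pieces of earlier hulls, and spends logarithmic time per update and per *distinct* hull edge. We show that the maximum number of distinct hull edges over $n$ arbitrary updates is $\Theta(n\log\log n)$.

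**Keywords:** Data Structures, Convex Hulls, Combinatorial Geometry

## 1 Introduction

We study how fast the convex hull of a changing planar point set can be kept in a search tree.

**Explicit convex hulls.** Let $P$ be a set of $n$ points whose convex hull has $h$ vertices. An *explicit* hull structure stores the upper and the lower hull of $P$, at all times, in balanced trees of height $O(\log h)$. These trees support:

- *decomposable queries*, such as finding the extreme point in a direction or the tangents through a point;
- *non-decomposable queries*, such as finding the edges that cross a line; and
- *aggregate queries*, such as the area, the perimeter, the number of vertices, or the $i$-th vertex.

Overmars and van Leeuwen [14] maintain an explicit hull in $O(\log^2 n)$ time per update, and many algorithms inherit this bound. A recent example is the dynamic learned index of Gæde, van der Hoog, Rotenberg and Stordalen [9], which searches hull trees to decide whether one line fits a set of points within error $\varepsilon$. Its authors identify hull maintenance as a main source of overhead.

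**Implicit convex hulls.** Updates become cheaper if the hull need not be stored. Chan [4] answers decomposable queries in $O(\log n)$ time with $O(\log^{1+\delta}n)$ amortised update time, for any constant $\delta>0$. The update time was lowered to $O(\log n\log\log n)$ [2, 13], and then to the optimal $O(\log n)$ by Brodal and Jacob [3]. For non-decomposable queries, Chan obtains query and amortised update time $O(\log^{3/2}n)$ deterministically [4], and $2^{O(\sqrt{\log\log n\log\log\log n})}\log n$ with randomisation [5]. None of these structures supports aggregate queries.

**Restricted updates.** Faster explicit structures are known for insertions only [15], deletions only [11], simple paths [1] and sliding windows [18]. For arbitrary updates, van der Hoog, Reinstädtler and Rotenberg [12] note in 2026 that [14] is still the best known explicit method. This is our first question:

> "Can an explicit convex hull be maintained under arbitrary updates in $o(\log^2 n)$ time?"

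**Intermezzo: counting hull edges.** One update can hide or expose $\Theta(n)$ edges, so $n$ updates can cause $\Theta(n^2)$ changes to the hull. However, most of these changes repeat earlier edges. The structure of [14] stores every hull edge as one of its bridges, and an update changes $O(\log n)$ bridges. So only $O(n\log n)$ *distinct* edges ever appear.

Bounds of the form $O(n\alpha(n))$ for such counts go back to Tamir [16], where $\alpha$ is the inverse Ackermann function. For first-in-first-out updates, Chan and Pratt [7] bound the number of hull changes by $O(n\alpha(n))$ and use this to maintain the hull area. Together with Hershberger, they improve the bound to $O(n)$ [6]. This suggests a second question:

> "How many distinct edges can appear on the hull during $n$ arbitrary updates?"

**Contribution and organization.** We answer both questions, starting with the second. Section 3 proves an upper bound of $O(n\log\log n)$ distinct edges, and Section 4 gives a matching construction. In particular, an $O(n\alpha(n))$ bound does not hold for arbitrary updates. (We have not checked the exact hypotheses of [16], and we use no result from it.)

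Section 5 presents a data structure that spends $O(\log n)$ amortised time per update and per distinct edge. This gives our main result, Theorem 15: an explicit hull with $O(\log n\log\log n)$ amortised update time. An explicit hull can be used to sort, so $\Omega(\log n)$ time is necessary in the algebraic computation tree model. Section 6 derives the queries, including the single-line fitting test of [9] for points with fixed coordinates.

We borrow several ideas. Keeping hidden hull pieces in concatenable queues comes from [14]. Discovering a hull by recursive extreme-point queries is the method of Eisner and Severance [8], also familiar from Quickhull. Our distinction between local and global points, and our product construction, are modelled on upper and lower bound arguments for Davenport–Schinzel sequences [10, 19].

## 2 Preliminaries

We work on the real RAM, and logarithms have base 2. A point that is deleted and inserted again counts as a new point. We assume that the points ever inserted are in *general position*: no two share an $x$-coordinate and no three are collinear. Appendix A removes this assumption.

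We write $\mathrm{UH}(X)$ for the upper hull of a point set $X$, viewed as a path from left to right. Lower hulls are symmetric. For a segment $ab$, the point $a$ is always left of $b$. The *range* of $ab$ is the open interval $(a.x,b.x)$. A segment *spans* a point $p$ if its range contains $p.x$. Two segments *overlap* if their ranges intersect.

**Definition 1.** A *history* of length $m$ is a point set $Q$ in general position in which every point has a *lifetime*, a nonempty interval of $\{1,\dots,m\}$. Let $Q_t$ be the set of points alive at time $t$. A segment *appears* at time $t$ if it is an edge of $\mathrm{UH}(Q_t)$. The *edges of the history* are the segments that appear at least once.

**Observation 2.** If $ab$ is an edge of $\mathrm{UH}(X)$ and $a,b\in Y\subseteq X$, then $ab$ is an edge of $\mathrm{UH}(Y)$.

**Observation 3.** Let $e$ be an edge of $\mathrm{UH}(X)$, and let $f\ne e$ be an overlapping segment with endpoints in $X$. Then $f$ is strictly below $e$ on their common range. Hence $f$ is not an edge of $\mathrm{UH}(Y)$ for any $Y$ that contains the endpoints of $e$.

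Indeed, both endpoints of $f$ are on or below the line through $e$, and at least one is strictly below it. The second claim follows by exchanging the roles of $e$ and $f$.

**Known tools.** We use four results as black boxes. All use linear space, and the first three have worst-case bounds.

- **Search trees** [17]. A leaf-oriented red-black tree supports an insertion or deletion in $O(\log n)$ time with $O(1)$ rotations.
- **Concatenable queues** [17]. Lists can be stored in balanced binary trees that support searching, splitting, joining, and finding the root from a leaf, in $O(\log n)$ time.
- **Bridges** [14]. Let two upper hulls be separated by a vertical line and stored in concatenable queues. Their *bridge* is the edge that connects them in the upper hull of their union. It can be found in $O(\log n)$ time.
- **Extreme points** [3, Theorem 1]. A planar point set can be maintained deterministically in $O(\log n)$ amortised time per update, such that an extreme point in any query direction can be found in $O(\log n)$ time.

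## 3 Counting the edges of a history

We first count the edges incident to a set that only loses points. The other points may behave arbitrarily.

**Lemma 4.** Consider a history and a time interval $W=[t_0,t_1]$. Let $B$ be the set of points whose lifetime meets $W$ but does not contain $W$. Let $A$ be a set of points that are all alive at $t_0$, or all alive at $t_1$. Then at most $6|A|+4|B|$ edges with an endpoint in $A$ appear during $W$.

*Proof.* By reversing time if necessary, assume that all of $A$ is alive at $t_0$. Then $A_t:=A\cap Q_t$ only shrinks as $t$ runs through $W$.

For $a\in A_t$, let $S_t(a)$ be the set of slopes of the lines through $a$ that have no point of $A_t$ strictly above them. This set only grows while $a$ is alive. It is nonempty exactly when $a$ is a vertex of $\mathrm{UH}(A_t)$, and it is then determined by the neighbours of $a$ on that hull. Put $S_{t_0-1}(a)=\emptyset$. Call $(a,t)$ an *event* if $t\in W$, $a\in A_t$ and $S_t(a)\neq S_{t-1}(a)$.

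There are at most $3|A|$ events. Each $a$ has at most one event with $S_{t-1}(a)=\emptyset$. In any other event, a neighbour of $a$ on $\mathrm{UH}(A_{t-1})$ is absent from $A_t$. Each point disappears once, and it has at most two neighbours at that moment.

We now count the edges $ab$ whose left endpoint $a$ is in $A$. For each, fix a time $t\in W$ at which it appears. Its slope lies in $S_t(a)$. Let $r\le t$ be the first time in $W$ such that its slope lies in $S_r(a)$, and note that $(a,r)$ is an event. Let $d\ge t$ be the last time in $W$ at which $a$ is alive. At least one of three cases applies.

1. **$b$ is alive throughout $[r,d]$.** We charge $ab$ to the event $(a,r)$. Two edges with the same charge would overlap, and all their endpoints would be alive at both of their chosen times. This contradicts Observation 3.

2. **$b$ is not alive at $r$.** Then $b\in B$, and its lifetime starts at some $s\in(r,t]$. The slope of $ab$ lies in $S_s(a)$, so $ab$ is the edge of $\mathrm{UH}(A_s\cup\{b\})$ that ends in $b$. Each $b$ has at most one such edge.

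3. **$b$ is not alive at $d$.** Then $b\in B$, and $a$ is alive at every time in $W$ at which $b$ is alive. By Observation 3, each $b$ has at most one such edge.

This gives at most $3|A|+2|B|$ edges. The edges whose right endpoint is in $A$ are counted symmetrically. ∎

**Theorem 5.** A history with $n$ points and length at most $2^{2^k}$ has at most $(30k+2)n$ edges. In particular, $n$ updates to an initially empty set produce $O(n\log\log n)$ distinct hull edges.

*Proof.* We use induction on $k$. For $k=0$ there are at most two hulls, and hence at most $2n$ edges.

Let $k\geq1$ and $\mu=2^{2^{k-1}}$. Pad the history to length $\mu^2$, and cut time into $\mu$ *blocks* of length $\mu$. A point is *local* if its lifetime lies within one block, and *global* otherwise. A global point whose lifetime meets a block $W$ is *full* in $W$ if its lifetime contains $W$, and *partial* in $W$ otherwise. For each edge, fix a block $W$ in which it appears. We classify the edge by its endpoints.

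- **Some endpoint is partial in $W$.** A partial point is alive at exactly one end of $W$. We apply Lemma 4 twice per block, once for each end. Every point is partial in at most two blocks, and belongs to the set $B$ of at most two blocks. So there are at most $6\cdot 2n+2\cdot4\cdot2n=28n$ such edges.

- **One endpoint is local and the other is full in $W$.** By Observation 3, a local point has at most one such edge on each side. So there are at most $2n$ such edges.

- **Both endpoints are local.** By Observation 2, the edge belongs to the history formed by the local points of $W$. This history has length $\mu$.

- **Both endpoints are full in $W$.** Form a history of length $\mu$ with one time step per block. A global point is alive in the blocks in which it is full, and is omitted if there are none. By Observation 2, the edge belongs to this history.

The histories in the last two cases have pairwise disjoint point sets. By induction, they have at most $(30(k-1)+2)n$ edges together. Adding $30n$ completes the proof. ∎

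## 4 Constructing a history with many edges

We show that Theorem 5 is tight. It is convenient to describe points by intervals. For a bounded open interval $I=(l,r)$, define
$$f_I(x)=(x-l)(r-x)\qquad\text{and}\qquad p_I=(l+r,\,-lr).$$
The function $f_I$ is positive on $I$ and negative outside the closure of $I$.

Let $\mathcal I$ be a finite set of intervals. A pair $\{I,J\}\subseteq\mathcal I$ is a *peak* if the linear function $f_I-f_J$ changes sign at some $x$ where $f_I(x)>0$ and $f_I(x)>f_K(x)$ for all $K\in\mathcal I\setminus\{I,J\}$. Since $f_K(x)+x^2=\langle p_K,(x,1)\rangle$, the points $p_I$ and $p_J$ are then the only extreme points in direction $(x,1)$. So every peak gives an edge of the upper hull of $\{p_K:K\in\mathcal I\}$.

A real number is *free* for $I\in\mathcal I$ if it lies outside the closure of every other interval of $\mathcal I$.

**Definition 6.** A *schedule of order $N$* consists of $N$ red and $N$ blue intervals with pairwise distinct endpoints, and a sequence that inserts each interval once and later deletes it. We require the following of the intervals that are present:

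- **(R)** Just before a red interval is deleted, one of its points is free for it.
- **(B)** Just before a blue interval is deleted, its left endpoint is free for it.

The *peaks of the schedule* are the pairs that form a peak at some moment.

Properties (R) and (B), and all peaks, survive any sufficiently small perturbation of the endpoints.

**Lemma 7.** If there is a schedule of order $N$ with $E$ peaks, then there is a schedule of order $2N^2$ with at least $2NE+N^2$ peaks.

*Proof.* Let the given schedule $\Sigma$ have red intervals $R_1,\dots,R_N$ and blue intervals $J_1,\dots,J_N$, with $J_j=(l_j,r_j)$. By (R), we can choose $\delta>0$ and numbers $z_i\notin\{l_1,\dots,l_N\}$ with the following property. The interval $Z_i=[z_i-\delta,z_i+\delta]$ lies in $R_i$, and all of $Z_i$ is free for $R_i$ just before $R_i$ is deleted.

Let $\eta>0$ be sufficiently small, and put $\varphi_j(u)=l_j+\eta u$. We make $2N$ copies of $\Sigma$, keeping all colours.

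- For each $j$, *small copy $j$* is the image of $\Sigma$ under $\varphi_j$. It lies within distance $O(\eta)$ of $l_j$.
- For each $i$, *large copy $i$* is $\Sigma$ with every $J_j$ replaced by $J_j^i=(\varphi_j(z_i),r_j)$. This is a perturbation of size $O(\eta)$.

There are now $2N^2$ intervals of each colour. The new sequence has one *round* for each step of $\Sigma$.

- If the step is not the deletion of a red interval, we perform it in every small copy.
- If the step deletes $R_i$, we run large copy $i$ from start to finish. For each $j$, we delete $\varphi_j(R_i)$ immediately before we delete $J^i_j$.

Between rounds, no large interval is present and all small copies are in the same state of $\Sigma$.

*Old peaks.* The small copies lie in disjoint neighbourhoods, so each shows all its $E$ peaks between rounds. The peaks of a large copy have heights bounded away from $0$ as $\eta\to0$, whereas $f_K\le O(\eta^2)$ for every small interval $K$. So each large copy also keeps its $E$ peaks.

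*New peaks.* Consider the moment just before $\varphi_j(R_i)$ is deleted. We claim:

> $(\ast)$ No present interval, other than $\varphi_j(R_i)$ and $J_j^i$, has a closure that meets $\varphi_j(Z_i)$.

For large intervals, this follows from (B), because large copy $i$ is about to delete $J^i_j$. For small copy $j$, it follows from the choice of $Z_i$. The other small copies lie away from $l_j$.

At $x=\varphi_j(u)$ we have
$$f_{\varphi_j(R_i)}(x)=\eta^2f_{R_i}(u)\qquad\text{and}\qquad f_{J_j^i}(x)=\eta\,(u-z_i)(r_j-l_j-\eta u).$$
The first value is larger at $u=z_i$. For small $\eta$, the second is larger at $u=z_i+\delta$. So the two functions cross inside $\varphi_j(Z_i)$ at positive height. By $(\ast)$, the functions of all other present intervals are negative there. Hence $\{\varphi_j(R_i),J_j^i\}$ is a peak, and we obtain $N^2$ new peaks.

*Properties (R) and (B).* There are four kinds of interval.

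- For a small red interval $\varphi_j(R_i)$, the point $\varphi_j(z_i-\delta)$ lies left of $J_j^i$. It is free by $(\ast)$.
- For a large blue interval $J_j^i$, the left endpoint $\varphi_j(z_i)$ is free by $(\ast)$, since $\varphi_j(R_i)$ has just been deleted.
- A small blue interval is deleted while no large interval is present, so it inherits (B).
- For a large copy of $R_i$, the point $z_i$ remains free, since it lies away from every $l_j$.

A final small perturbation makes all endpoints distinct. ∎

**Theorem 8.** For $n=2^{2^k}$, there is a sequence of $n$ insertions and $n$ deletions during which at least $\frac14 n\log\log n$ distinct edges appear on the upper hull. Hence the maximum number of distinct hull edges over $n$ updates is $\Theta(n\log\log n)$.

*Proof.* Inserting and deleting a red interval, and then a blue one, is a schedule of order 1. Apply Lemma 7 $k$ times. If a schedule has $\nu=2N$ intervals and $E$ peaks, then the next has $\nu^2$ intervals and at least $\nu E+\nu^2/4$ peaks. So each application squares the number of intervals and adds at least $1/4$ to the number of peaks per interval. We end with $n$ intervals and at least $nk/4$ peaks.

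The map $(l,r)\mapsto(l+r,-lr)$ has Jacobian determinant $r-l\ne0$. So a small perturbation puts the points $p_I$ in general position. For other sequence lengths, take the largest construction that fits and run perturbed copies of it one after another. The upper bound is Theorem 5. ∎

## 5 Dynamically maintaining an explicit hull

Let $P_t$ be the point set after $t$ updates, with $P_0=\emptyset$, and let $H_t=\mathrm{UH}(P_t)$. We keep pieces of earlier hulls and assemble $H_t$ from them. We never repair a piece while it is hidden. The main difficulty is that one inserted point may lie above many hidden pieces, and we cannot afford to cut them all. We instead record its effect on all of them in a single number.

### 5.1 Defining the data structure

We store the current set $P$ in the extreme-point structure of [3]. We also store $P$, ordered by $x$-coordinate, in the leaves of a red-black tree $T$.

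We maintain a set of segments between points of $P$, called *links*. A segment $ab$ has three *slots*:

- the right side of $a$,
- the left side of $b$, and
- the lowest common ancestor $\mathrm{lca}(a,b)$ in $T$.

Two segments that share a slot overlap. For a node of $T$, this holds because both segments cross the gap between its two subtrees.

Every link is recorded in its three slots, and each slot will hold at most one link. The links therefore partition $P$ into $x$-monotone paths, which we call *chains*. A chain may be a single point. We store each chain in a concatenable queue.

Each chain $C$ with at least one link has an integer *stamp* $\sigma(C)\geq 1$, stored at its root. The stamp of a link is the stamp of its chain. Each point $p$ has an integer *threshold* $\tau(p)$, and each node of $T$ stores the maximum threshold in its subtree. The total space is $O(n)$. We maintain three invariants.

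- **(I1)** No two links share a slot.
- **(I2)** Every chain $C$ with at least one link is a subpath of $H_{\sigma(C)}$.
- **(I3)** The threshold $\tau(p)$ is less than the time at which $p$ was inserted. If a link of a chain $C$ spans a point $p\in P$, then $p$ lies above that link if and only if $\tau(p)\geq\sigma(C)$.

To *remove* a link, we clear its slots and split its chain. Both parts inherit the stamp. This takes $O(\log n)$ time and preserves the invariants.

### 5.2 Performing an update

Update $t$ inserts or deletes a point $p$. It has three steps.

1. If $p$ is deleted, remove its links and discard its chain. If $p$ is inserted, make it a chain of its own. Update the extreme-point structure and $T$. Before each rotation in $T$, remove the links held by the two rotated nodes. Finally, if $p$ is inserted, set $\tau(p)$ to the stamp of the highest link that spans $p$ and passes below it, or to $0$ if there is none.

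2. Call an edge of $H_t$ *missing* if it is not a link. Find all missing edges.

3. For each missing edge, remove the links in its three slots; we say that the edge *evicts* them. Then *create* a link for each missing edge, joining the chains at its endpoints. Give the chain that contains $H_t$ the stamp $t$.

Adding or deleting a leaf of $T$ does not change the lowest common ancestor of two other leaves. A rotation can only move it from one rotated node to the other. So *a link keeps the same three slots for as long as it exists*.

**Lemma 9.** Step 1 preserves the invariants and removes $O(1)$ links. It takes $O(\log n)$ time, plus one update of the extreme-point structure.

*Proof.* The point $p$ has at most two links, and there are $O(1)$ rotations. It remains to handle the threshold of an inserted point $p$.

Every link that spans $p$ is held by an ancestor of $p$ in $T$. So we find the highest link below $p$, and then the stamp of that one link, in $O(\log n)$ time. All stamps are less than $t$, so $\tau(p)<t$.

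Let $e\neq f$ be links that span $p$, with stamps $s_e\geq s_f$. By (I2), the endpoints of $f$ belong to $P_{s_f}$. They are still present, so they also belong to $P_{s_e}$. Since $e$ is an edge of $H_{s_e}$, Observation 3 shows that $f$ is strictly below $e$. Thus the links that span $p$ have strictly increasing stamps from bottom to top. The links below $p$ are therefore exactly those with stamp at most $\tau(p)$, which is (I3). ∎

**Lemma 10.** Given the $k$ missing edges, Step 3 takes $O((k+1)\log n)$ time and preserves the invariants. Afterwards, $H_t$ is a chain.

*Proof.* We perform at most $3k$ splits and $k$ joins. Edges of $H_t$ do not overlap, so no two of them share a slot. Hence no edge of $H_t$ is evicted, and (I1) holds afterwards.

Every edge of $H_t$ is now a link. Since $H_t$ runs from the leftmost to the rightmost point, it is a whole chain. It has stamp $t$, so it satisfies (I2). It satisfies (I3) because no point lies above it and all thresholds are less than $t$. Every other chain is a subpath of an earlier chain with the same stamp. ∎

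### 5.3 Finding the missing edges

We now implement Step 2. Write $H=H_t$, and let $H[u,w]$ denote its subpath between vertices $u$ and $w$. A link is *clean* if no point of $P$ that it spans lies above it. Every link that is an edge of $H$ is clean.

Let `reach_right`$(u)$ be the longest path of clean links that starts at $u$ and runs to the right. It may consist of $u$ alone. Define `reach_left` symmetrically.

**Lemma 11.** The far end of `reach_right`$(u)$, or of `reach_left`$(u)$, can be found in $O(\log n)$ time.

*Proof.* Let $C$ be the chain of $u$, and assume that it has a link. Using the maxima in $T$, find the first point $p$ to the right of $u$ with $\tau(p)\geq\sigma(C)$.

By (I2), every vertex of $C$ was inserted no later than time $\sigma(C)$. By (I3), its threshold is less than $\sigma(C)$, so $p$ is not a vertex of $C$. Again by (I3), every link of $C$ that lies between $u$ and $p$ is clean, and a link of $C$ that spans $p$ is not. So we return the last vertex of $C$ left of $p$, or the last vertex of $C$ if $p$ does not exist. The other direction is symmetric. ∎

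**Lemma 12.** Let $D$ be a path of clean links. Let $u$ and $w$ be vertices of $H$ in the closed vertical slab between the ends of $D$. Then $H[u,w]$ has no missing edge.

*Proof.* By (I2), $D$ is concave. Its vertices are in $P$, and no point of $P$ in the slab is above it. So $D$ is the upper hull of the points in the slab. By Observation 2, every edge of $H[u,w]$ is an edge of $D$. ∎

If $|P|\geq 2$, we run Algorithm 1 on the leftmost and the rightmost point of $P$. Otherwise, no edge is missing.

**Algorithm 1.** `connect`$(u,w)$, for vertices $u$ and $w$ of $H$ with $u$ left of $w$.

```
1  R  ← reach_right(u)
2  if R ends at w or to the right of w then return
3  L  ← reach_left(w)
4  R' ← the subpath of R on the vertices strictly left of all of L
5  ab ← the bridge of R' and L
6  q  ← an extreme point of P in the direction of the upward normal of ab
7  if q lies on the line through ab then report ab
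8  else connect(u, q); connect(q, w)
```

**Lemma 13.** If $H[u,w]$ has $k$ missing edges, then `connect`$(u,w)$ reports exactly these edges, in $O((k+1)\log n)$ time.

*Proof.* Each call takes $O(\log n)$ time, excluding its recursive calls. For line 5, we split $R'$ and $L$ out of their queues and join them back afterwards, which changes no link or stamp. We show by induction on $k$ that the output is correct and that there are $\max(1,2k-1)$ calls.

If $k=0$, then $H[u,w]$ is a path of clean links, and we return in line 2.

Let $k\geq1$. By Lemma 12, we do not return in line 2. Let $u'$ be the left endpoint of the first missing edge of $H[u,w]$, and let $w'$ be the right endpoint of the last one. Then $H[u,u']\subseteq R$ and $H[w',w]\subseteq L$. Since $H[u',w]$ has a missing edge, Lemma 12 shows that $u'$ is strictly left of $L$. Hence $H[u,u']\subseteq R'$. So $R'$ and $L$ are nonempty concave paths between $u$ and $w$, separated by a vertical line, and their bridge $ab$ exists.

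**Suppose first that $q$ is on the line through $ab$.** Then $ab$ is an edge of $H$. By Lemma 12, neither $H[u,a]$ nor $H[b,w]$ has a missing edge. So $k=1$, and $ab$ is the missing edge.

**Suppose next that $q$ is strictly above this line.** The point $q$ is a vertex of $H$, and it belongs to neither $R'$ nor $L$. If $q$ were left of $u$, then $u$ would be strictly below the segment $qb$. This is impossible for a vertex of $H$. Symmetrically, $q$ is not right of $w$.

It follows that $q$ lies strictly between $u'$ and $w'$. So $H[u,q]$ and $H[q,w]$ have $k_1\geq 1$ and $k_2\geq1$ missing edges, with $k_1+k_2=k$. By induction, exactly these edges are reported, using $1+(2k_1-1)+(2k_2-1)=2k-1$ calls. ∎

### 5.4 Bounding the number of missing edges

An edge may be created, removed and created again. We show that this costs only a constant factor.

**Lemma 14.** Consider $m$ consecutive updates whose resulting hulls have $E$ distinct edges in total. These updates create at most $4E+O(m)$ links.

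*Proof.* We claim that an edge evicts nothing if it has been created before. Suppose that $e$ is created at times $s<t$, and that at time $t$ one of its slots holds a link $f$. Then $e$ and $f$ are distinct and overlap. Let $r<t$ be the time at which $f$ was last created. It has been a link ever since.

- **Suppose that $r\geq s$.** The endpoints of $e$ are in $P_s$ and in $P_t$, and hence in $P_r$. The endpoints of $f$ are in $P_t$. But $e$ is an edge of $H_t$ and $f$ is an edge of $H_r$. This contradicts Observation 3.

- **Suppose that $r<s$.** Both $e$ and $f$ were links after update $s$, so they shared no slot then. Endpoint slots never change, so the slot they share at time $t$ is a node $v$ of $T$. This node has held $f$ since time $r$, so it has taken part in no rotation since then. It was therefore already the lowest common ancestor of the endpoints of $e$ after update $s$. This contradicts (I1).

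This proves the claim. Consequently, the $m$ updates perform at most $3E$ evictions. By Lemma 9, they remove $O(m)$ other links. Each creation is either the first creation of its edge during these updates, or it follows a removal of that edge during these updates. So there are at most $E+3E+O(m)$ creations. ∎

**Theorem 15.** There is a deterministic data structure that maintains an initially empty planar point set under insertions and deletions, using $O(n)$ space and $O(\log n\log\log n)$ amortised time per update. Here $n$ is the current number of points. After every update, the upper and the lower hull are stored in balanced search trees of height $O(\log h)$.

*Proof.* We use one copy of our structure for each hull. By Lemma 10, the hull is the chain of the leftmost point, and the queue of this chain is the required tree. By Lemmas 9, 10 and 13, an update that creates $k$ links takes $O((k+1)\log n)$ time. The extreme-point structure adds $O(\log n)$ amortised time.

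For the analysis only, divide the updates into phases. A phase that starts with $n_0$ points lasts for $\max(1,\lfloor n_0/2\rfloor)$ updates. Phases with $n_0<4$ take constant time. In any other phase we have $n=\Theta(n_0)$ throughout, and the phase forms a history with $O(n_0)$ points and length $O(n_0)$.

By Theorem 5 and Lemma 14, such a phase creates $O(n_0\log\log n_0)$ links. It therefore takes $O(n_0\log n_0\log\log n_0)$ time, which we charge to its $\Theta(n_0)$ updates. An unfinished last phase is charged to the preceding phase, whose starting size is within a constant factor. ∎

## 6 From an explicit hull to queries

Queries read only the two hull trees, so their bounds hold in the worst case.

**Corollary 16.** Within the bounds of Theorem 15, we can support:

- the number of vertices, the area and the perimeter of the hull, in $O(1)$ time;
- extreme-point, tangent, containment, line-intersection and $i$-th-vertex queries, in $O(\log h)$ time; and
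- reporting $k$ consecutive hull vertices, in $O(k+\log h)$ time.

*Proof.* Give each link $ab$ three weights: $1$, the signed trapezoid area $(b.x-a.x)(a.y+b.y)/2$, and its length. (Only the length needs square roots.) Store these weights at the leaf of $a$, and store subtree sums in all queues. Splits and joins maintain the sums at no asymptotic cost. The first item is then read from the two roots. The other items are standard searches in a hull tree; see [14]. ∎

The same argument maintains the sum over all hull edges of any weight that can be computed in constant time from the two endpoints.

We now return to the question in [9, Section 3] of whether a single line fits all points. We measure error vertically, as [9] does for its vertical $\varepsilon$-covers.

**Corollary 17.** Within the bounds of Theorem 15, we can find in $O(\log h)$ time a line that minimises the maximum vertical distance to $P$. In particular, for any query value $\varepsilon$, we can decide whether one line is within vertical distance $\varepsilon$ of all points.

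*Proof.* Assume that $|P|\geq3$. View the upper and the lower hull as functions $U$ and $L$. Let $x^*$ be the rightmost maximiser of the concave function $g=U-L$. The convex hull contains a vertical segment of length $g(x^*)$, so every line has error at least $g(x^*)/2$. Since $x^*$ maximises $g$, the two hulls have parallel supporting lines at $x^*$. The line midway between them attains this error.

To find $x^*$, we descend both trees, where each internal node corresponds to an edge. Let $e$ and $f$ be the current upper and lower edges.

- If the slope of $e$ is at least the slope of $f$, then $g$ is nondecreasing up to the leftmost of their two right endpoints. So $x^*$ is at or right of that endpoint. We move to the right child in the tree of that edge.
- Otherwise, $g$ is decreasing from the rightmost of their two left endpoints onwards. So $x^*$ is at or left of that endpoint. We move to the left child in the tree of that edge.

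In each tree, $x^*$ stays between the first and the last vertex of the current subtree. After $O(\log h)$ steps, one descent reaches a leaf, which gives $x^*$. One more search finds the edges of both hulls at $x^*$, and with them a common supporting slope. ∎

## 7 Conclusion

Our starting point was the following question:

> "Can an explicit convex hull be maintained under arbitrary updates in $o(\log^2 n)$ time?"

In the amortised sense it can, and $O(\log n\log\log n)$ time suffices. Our method converts an extreme-point structure into an explicit one using only balanced trees. The earlier structure of [2] could replace [3] without changing the bound.

**Counting hull edges.** The analysis led to a second question:

> "How many distinct edges can appear on the hull during $n$ arbitrary updates?"

The answer is $\Theta(n\log\log n)$. To reach $O(\log n)$ update time, a structure must therefore spend $o(\log n)$ time on the average distinct edge.

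**Closing thoughts.** Three problems remain open. The first is the $\log\log n$ gap to the sorting lower bound. The second is a worst-case bound: one deletion may expose many edges that have never appeared before, and our structure then computes them all. The third is to support splitting and joining of point sets, and the coordinate shifts caused by changing ranks. The learned index of [9] needs these operations, so our result does not by itself improve its $O(\log^2 n)$ update time.

## A Removing the general position assumption

Take positive infinitesimals $\delta_1\gg\delta_2\gg\delta_3$, each smaller than every power of the previous one. If update $t$ inserts the point $(x,y)$, we symbolically replace it by
$$(\tilde x,\;y+\delta_2\tilde x^2),\qquad\text{where }\tilde x=x+\delta_1y+\delta_3t.$$

All values $\tilde x$ are distinct, even if a location is inserted again after its deletion. In the orientation determinant of three perturbed points, the coefficient of $\delta_2$ is the Vandermonde determinant of their values $\tilde x$. This is nonzero, so no three perturbed points are collinear.

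Non-collinear triples keep their orientation. Among three distinct collinear locations, the middle one moves below the segment between the other two. So the perturbed upper hull consists of exactly the true hull vertices, clockwise from the lexicographically smallest to the lexicographically largest. The other half of the hull is obtained in the same way after rotating the input by $180^\circ$.

All geometric predicates, in our algorithm and in [3, 14], are signs of polynomials of constant degree. They can therefore be evaluated on perturbed points in constant time. For any finite update sequence, the infinitesimals can be replaced by small reals that give the same signs, so the analysis is unchanged. The weights in Corollary 16 are computed from the original coordinates.
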